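\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bG}{\mathbf G}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fy}{\mathfrak y}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{The Grothendieck--Serre property for principal bundles over families of retract rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a regular semi-local domain containing a field, finite or not, and let $K$ be its fraction field. By theorems of Fedorov--Panin and Panin, a principal bundle under a reductive $R$-group scheme has an $R$-point if it has a $K$-point. We prove the same for the total space of a principal bundle over any smooth projective $R$-scheme $Y$ with retract rational fibres. The result also holds for unramified rings of mixed characteristic. The main new point is that $Y$ itself has a section, although it may vary in moduli and need not carry a group action. We prove this also over ramified regular local rings whose residue characteristic is at least the relative dimension of $Y$. Over an arbitrary Noetherian semi-local ring we give a necessary and sufficient condition for a section to exist.
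\end{abstract}

\section{Main results}\label{s:main}

All rings are commutative and Noetherian. Let $R$ be a regular semi-local domain with fraction field $K$, and let $\bG$ be a reductive group scheme over $R$. The Grothendieck--Serre conjecture predicts that the implication
\[
 \cG(K)\ne\emptyset\ \Longrightarrow\ \cG(R)\ne\emptyset
\]
holds for every principal $\bG$-bundle $\cG$ over $R$. It was proved by Fedorov and Panin \cite{FP} for rings containing an infinite field, by Panin \cite{Pa} for rings containing a finite field, and recently by Liu \cite{Liu} for unramified rings. We extend this implication to schemes that need not become constant on any \'etale cover of $\spec R$.

An integral variety $V$ over a field is \emph{retract rational} if the inclusion of some non-empty open subset into $V$ factors through an open subset of an affine space. Rational and stably rational varieties are retract rational. We consider smooth projective $R$-schemes $Y$ such that
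\[
 \text{every fibre of $Y$ that has a rational point is retract rational.}\tag{$*$}
\]

\begin{thm}\label{MainThm}
Let $R$ be a regular semi-local domain that contains a field or, more generally, is flat with geometrically regular fibres over a Dedekind ring. Let $Y$ be a smooth projective $R$-scheme satisfying $(*)$. Let $\bG$ be a reductive group scheme over $R$, and let $\cG$ be a principal $\bG$-bundle over $Y$. If the $R$-scheme $\cG$ has a $K$-point, then it has an $R$-point.
\end{thm}

The case $Y=\spec R$ is the theorem of \cite{FP,Pa,Liu}. We use that case at the very end, to pass from $Y$ to $\cG$. The rest of the paper is independent of it and concerns $Y$, for which we prove more.

Say that an $A$-scheme $Y$ has the \emph{lifting property over $A$} if $Y(B)\to Y(B/I)$ is surjective for every semi-local $A$-algebra $B$ and every ideal $I\subset B$. Taking $I=B$, we see that this includes $Y(B)\ne\emptyset$.

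\begin{thm}\label{SectionThm}
Let $R$ be a regular semi-local domain. Let $Y$ be a smooth projective $R$-scheme that satisfies $(*)$ and has a $K$-point, and set $N=\dim Y_K$. Assume one of the following:\\
{\rm(a)} $R$ is as in Theorem~\ref{MainThm};\\
{\rm(b)} $R$ is local of mixed characteristic $(0,p)$, and either $p\ge N$ or $p$ does not divide the degree of $Y$ in some projective embedding over $R$;\\
{\rm(c)} $N\le2$.\\
Then $Y$ has the lifting property over $R$. In particular, $Y(R)\ne\emptyset$.
\end{thm}

In characteristic zero a hypothesis on the generic fibre is enough.

\begin{cor}
Let $R$ be a regular semi-local domain containing $\mathbb Q$, and let $Y$ be a smooth projective $R$-scheme such that $Y_K$ is stably rational over $K$. Then $Y$ has the lifting property over $R$. In particular, it has a section.
\end{cor}

\begin{proof}
By \cite{KT}, if $k$ has characteristic zero, then smooth proper $k[[t]]$-schemes with birational generic fibres have birational special fibres. Apply this to $Y\times\P^m$ and $\P^{N+m}$, successively along a regular system of parameters of $R_\fp$. We find that the fibre of $Y$ over each prime $\fp$ is stably rational. Since $Y(K)\ne\emptyset$, Theorem~\ref{SectionThm} applies.
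\end{proof}

Condition $(*)$ holds for twisted flag schemes and for families of del Pezzo surfaces of degree at least $5$. Here is an example with moduli. Suppose that $2\in R^\times$, and let $Y\subset\P^n_R$, $n\ge5$, be a smooth complete intersection of two quadrics such that $Y_K$ contains a line. The line specializes to every fibre, so every fibre is rational.

Theorem~\ref{SectionThm} is derived from the three results below. The first two require no regularity. Say that a projective $A$-scheme $Y$ has \emph{index one} if the following holds for every prime $\fp\subset A$: the integral closed subschemes of $Y$ that are finite and surjective over $\spec A/\fp$ have generic degrees with greatest common divisor $1$.

\begin{thm}\label{LiftThm}
Let $A$ be a semi-local ring, and let $Y$ be a smooth projective $A$-scheme with retract rational fibres. If $Y(A)\ne\emptyset$, then $Y$ has the lifting property over $A$.
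\end{thm}

\begin{thm}\label{CritThm}
Let $A$ be a semi-local ring, and let $Y$ be a smooth projective $A$-scheme with retract rational fibres. Then $Y(A)\ne\emptyset$ if and only if $Y$ has index one.
\end{thm}

For a finite set $T$ of variables, let $R(T)$ be the localization of $R[T]$ at the polynomials whose coefficients generate the unit ideal. It is semi-local.

\begin{thm}\label{IndexThm}
Let $R$ be a regular semi-local domain, and let $Y$ be a smooth projective $R$-scheme of pure relative dimension $N\ge1$ with a $K$-point. If one of the conditions {\rm(a), (b), (c)} of Theorem~\ref{SectionThm} holds, then $Y_{R(T)}$ has index one for some $T$.
\end{thm}

We do not obtain Theorem~\ref{SectionThm} for ramified rings of small residue characteristic. The only missing step there is Theorem~\ref{IndexThm}. We also do not know whether it suffices in general to impose $(*)$ on the generic fibre.

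Sections~\ref{s:lemmas} and~\ref{s:approx} contain the main construction. Theorems~\ref{LiftThm}, \ref{CritThm} and~\ref{IndexThm} are proved in Sections~\ref{s:lift}, \ref{s:crit} and~\ref{s:index}, and Section~\ref{s:final} puts them together.

The idea is the following. Instead of a section we look for a point of $Y$ over $A[z]/(P)$ with $P$ monic. Suppose that, modulo some ideal, this multisection splits into one unknown sheet and a prescribed remainder. Choose a rational retraction of an affine space onto an open part of $Y$. The poles of the retraction on the remainder are known in advance, so all its other poles lie on a single sheet. This allows us to perturb $P$ so that the splitting holds modulo a smaller ideal (Lemma~\ref{l:sheet}). Noetherian induction then splits off an actual section. The induction starts from rational curves in the closed fibres.

The closest earlier results on sections concern quadrics with $2$ invertible; see Panin--Pimenov \cite{PP}, Panin--Gaidai-Turlov \cite{PG} and, for all regular semi-local domains, Tursunbaev \cite{Tu}. Principal bundles under quasi-split groups over two-dimensional ramified rings are treated by Guo \cite{Guo}. Several ingredients below are borrowed. The relation between retract rationality and lifting is due to Saltman \cite{Sa}. Lemma~\ref{l:field} is a semi-local version, over any field, of a theorem of Banecki \cite{Ba} over infinite fields, and Lemma~\ref{l:correct} is in the spirit of his argument. The dilation in Section~\ref{s:approx} goes back to Quillen \cite{Qu} and is used in a similar way in \cite{Liu}. Section~\ref{s:index} adapts Chow's moving lemma \cite{Ro} and a construction from \cite{PP} and \cite[Lemma 2.1]{Tu}.

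\section{Some useful lemmas}\label{s:lemmas}

We write $\rad B$ for the Jacobson radical of $B$. Let $Y$ be a smooth quasi-projective scheme over a ring $A$. A \emph{chart} is an affine open $U\subset Y$ with a closed embedding $U\subset\A^n_A$. We denote its ideal by $J\subset A[x_1,\dots,x_n]$. For an $A$-algebra $C$ and $a\in C^n$, let $J(a)\subset C$ be the ideal generated by the values at $a$ of the elements of $J$.

We use the following facts freely.
\begin{itemize}
\item Every finite subset of $Y$ lies in a chart. A morphism from a semi-local scheme to $Y$ factors through $U$ if its closed points map to $U$.
\item Points over $B/I_1$ and $B/I_2$ that agree over $B/(I_1+I_2)$ glue to a point over $B/(I_1\cap I_2)$.
\item Points of a smooth affine scheme lift along henselian pairs \cite{El}.
\item If $Y(A)\ne\emptyset$, it suffices to check the lifting property for $I\subset\rad B$. Indeed, one can extend the given point by a fixed $A$-point at the maximal ideals not containing $I$. Consequently the lifting property passes to every open subscheme with an $A$-point.
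\item A rational map from a regular integral scheme $X$ to a proper scheme gives a point of the latter over every residue field of $X$ (Lang--Nishimura). In particular, a projective retract rational variety has a rational point.
\end{itemize}

Call $f\in A[x_1,\dots,x_n]$ \emph{retracting} if there is an $A$-morphism $\rho:(\A^n_A)_f\to U$ whose restriction to $U_f$ is the inclusion.

\begin{lem}\label{l:retract}
{\rm(i)} If $A$ is a field, $Y$ is retract rational and $U\ne\emptyset$, then some retracting $f$ is non-zero on $U$.\\
{\rm(ii)} If $Y$ has the lifting property over $A_\fp$, then for every finite set of points of $U$ over $\fp$ some retracting $f$ vanishes at none of them.
\end{lem}

\begin{proof}
(i) Extend the given rational map from $Y$ to an affine space to a rational map on $\A^n$ that is defined at the generic point of $U$. Then compose with the map back to $Y$.

(ii) Let $B$ be the semi-local ring of $\A^n_A$ at the given points. The tautological point over $B/JB$ lifts to $Y(B)$, and the lift lies in $U$. Spread it out.
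\end{proof}

\begin{lem}\label{l:correct}
For a retracting $f$ there is an integer $m\ge1$ with the following property. If $\fc$ is an ideal of an $A$-algebra $C$ and $a\in C^n$ satisfies $J(a)\subset f(a)^m\fc$, then there is $y\in U(C)$ with $y\equiv a\bmod\fc$.
\end{lem}

\begin{proof}
Let $j_1,\dots,j_s$ generate $J$. Write
\[
 \rho(x)=x+f^{1-m}\textstyle\sum_i c_ij_i,\qquad c_i\in A[x_1,\dots,x_n]^n,\quad m\ge1.
\]
Write $j_i(a)=f(a)^me_i$ with $e_i\in\fc$, and set $a'=a+f(a)\sum c_i(a)e_i$. Then $J(a')\subset f(a)\fc$. Over $C[1/f(a)]$ we have $a'=\rho(a)$, so a power of $f(a)$ kills $J(a')$. Hence $J(a')$ is nilpotent. Since $U$ is smooth, $a'\in U(C/J(a'))$ lifts to the required point.
\end{proof}

From now on $m$ denotes the integer attached in this way to $f$. We say that $r\ge1$ \emph{bounds the $h$-torsion} of a ring if every element killed by a power of $h$ is killed by $h^r$. Such an $r$ exists because rings are Noetherian.

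\begin{lem}\label{l:adjust}
Let $f$ be retracting, let $\fb$ be an ideal of an $A$-algebra $C$, and let $b\in U(C/\fb)$. Suppose that $h\in\rad C$ is divisible by $f(b)$ in $C/\fb$, and that $r$ bounds the $h$-torsion of $C/\fb$. Let $a\in C^n$ satisfy
\[
 a\equiv b\bmod\fb+(h^{m+r}),\qquad J(a)\subset(f(a)^mh^r).
\]
Then $b$ lifts to a point $y\in U(C)$ with $y\equiv a\bmod h^r$.
\end{lem}

\begin{proof}
In $C/\fb$ we have $f(a)-f(b)\in(h^2)\subset(hf(b))$. So there $f(a)$ is a unit multiple of $f(b)$ and divides $h$. Hence $b$ has a lift $a'\in C^n$ with $a'\equiv a\bmod f(a)^mh^r$. Then $f(a')$ is a unit multiple of $f(a)$, and $J(a')\subset(f(a)^mh^r)\cap\fb$.

If $f(a)^mh^re\in\fb$, then $h^{m+r}e\in\fb$, and so $h^re\in\fb$. Thus $J(a')\subset f(a')^m\fc$ for $\fc=\fb\cap(h^r)$. Apply Lemma~\ref{l:correct} to $a'$.
\end{proof}

A \emph{multisection of degree $d$} of $Y$ over $A$ is a pair $(P,a)$, where $P\in A[z]$ is monic of degree $d$ and $a\in Y(A[z]/(P))$. The next lemma is the key step of the paper.

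\begin{lem}\label{l:sheet}
Let $f$ be retracting, let $\bar A=A/\fa$, let $h\in\rad A$, and let $r$ bound the $h$-torsion of $\bar A$. Let $(Q,b)$ be a multisection of $U$ of degree $d$ over $\bar A$ such that $f(b)$ divides $h$ in $\bar A[z]/(Q)$. Let $(P,a)$ be a multisection of $U$ of degree $d+1$ over $A$, and let $t\in A$. Assume that, modulo $\fa+(h^{m+r})$,
\[
 P=(z-t)Q\quad\text{and}\quad a\text{ restricts to }b.
\]
Then there are a multisection $(P',a')$ of $U$ over $A$ and $t'\in A$, congruent to $(P,a)$ and $t$ modulo $h^r$, such that, modulo $\fa$,
\[
 P'=(z-t')Q\quad\text{and}\quad a'\text{ restricts to }b.
\]
\end{lem}

\begin{proof}
Represent $a$ by a vector in $A[z]^n$, so that $J(a)\subset(P)$, and set $\varphi=f(a)\in A[z]$. As in the previous proof, $\varphi$ divides $h$ in $\bar A[z]/(Q)$. Thus $h^m\in(\varphi^m,Q)$ in $\bar A[z]$, and in this ring we can write
\[
 P-(z-t)Q=h^r(\varphi^m\alpha+Q\beta).
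\]
Set $\lambda=z-t+h^r\beta$ and $\bar C=\bar A[z]/(P)$. Then $Q\lambda=-h^r\varphi^m\alpha$ in $\bar C$.

The $\bar A$-algebra $\bar C/(\lambda)$ is finite, and $z\equiv t\bmod h^r$ in it. By Nakayama's lemma it is a quotient of $\bar A$. Choose $\beta_0\in A$ with the same image in it as $\beta$, and set $t'=t-h^r\beta_0$. Then $z-t'\in\lambda\bar C$. Hence for some $\mu\in A[z]$ we have
\[
 (z-t')Q=h^r\varphi^m\mu\quad\text{in }\bar C.
\]
Divide with remainder in $A[z]$, say $\varphi^m\mu=P\nu+\delta$ with $\deg\delta\le d$, and set
\[
 P'=P+h^r\delta=P(1-h^r\nu)+h^r\varphi^m\mu.
\]
In $\bar A[z]$ the polynomials $P'$ and $(z-t')Q$ are monic of degree $d+1$ and congruent modulo $P$. So they are equal.

The element $1-h^r\nu$ is a unit in the finite $A$-algebra $C'=A[z]/(P')$. Therefore $J(a)C'\subset PC'\subset\varphi^mh^rC'$. The quotient $\bar A[z]/(Q)$ of $C'$ is free over $\bar A$, so $r$ bounds its $h$-torsion. Lemma~\ref{l:adjust}, applied to this quotient, gives the required $a'\in U(C')$.
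\end{proof}

\section{An approximation result}\label{s:approx}

Two points $y_0,y_1\in Y(B)$ are \emph{linked} if there are an open $\Omega\subset\A^1_B$ containing the sections $0$ and $1$ and a $B$-morphism $c:\Omega\to Y_B$ with $c(0)=y_0$ and $c(1)=y_1$.

\begin{prop}\label{p:approx}
Let $B$ be a semi-local ring, let $\fm,I\subset\rad B$ be ideals, and let $B^h$ be the henselization of $B$ along $\fm$. Let $Y$ be a smooth quasi-projective $B$-scheme that has the lifting property over $B_\fp$ for every prime $\fp\not\supset\fm$. Let $y_0\in Y(B)$ and $\bar y\in Y(B/I)$. Assume that some point $\hat y\in Y(B^h)$ is linked to $y_0$ and agrees with $\bar y$ modulo $I$. Then $\bar y$ lifts to $Y(B)$.
\end{prop}

\begin{proof}
Choose a chart $U$ containing $y_0$ and $\bar y$, hence also $\hat y$. After shrinking $\Omega$, the linking morphism takes values in $U$.

\smallskip
\emph{Step 1. For every power $\fa$ of $\fm$ there is a multisection $(P,a)$ of $U$ over $B$ such that, modulo $\fa$, we have $P=(z-1)z^d$, the point $a$ equals $\hat y$ on $\{z=1\}$, and it equals $y_0$ on $\{z^d=0\}$.}

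The point $\hat y$ and the linking morphism are defined over an \'etale $B$-algebra $E$ with $E/\fa E=B/\fa$. By Zariski's main theorem, $\spec E$ is open in $\spec D$ for a finite $B$-algebra $D$. Then $D/\fa D=B/\fa\times D'$, where the first factor is $E/\fa E$. Lift $(1,0)$ to $\theta\in D$. The $B$-module $D$ is generated by $\theta$ and lifts of generators of $D'$. In these generators, multiplication by $\theta$ is given by a matrix congruent to $\mathrm{diag}(1,0,\dots,0)$ modulo $\fa$. Its characteristic polynomial $P$ satisfies $P(\theta)=0$ and $P\equiv(z-1)z^d\bmod\fa$.

Set $C=B[z]/(P)$. Let $\Sigma\subset C$ be the set of lifts of the element $(1,0)$ of
\[
 C/\fa C=B/\fa\times(B/\fa)[z]/(z^d).
\]
The map $\Sigma^{-1}C\to\Sigma^{-1}D$, $z\mapsto\theta$, is finite and bijective modulo $\fa$, and $\fa$ lies in the radical of both rings. So the map is surjective. Moreover $\spec\Sigma^{-1}D$ lies in $\spec E$, and hence is flat over $B$. By flatness and Nakayama's lemma the map is also injective. We obtain a $B$-homomorphism $E\to C[1/g]$ for some $g\in\Sigma$. Pull the linking morphism back to $c:\Omega\to U$, with $\Omega$ open in $\spec C[1/g][u]$.

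Near the zero section we can write $c=y_0+u\alpha(u)/q(u)$. Here $\alpha$ and $q$ have coefficients in $C[1/g]$, we have $q(0)=1$, and $\{q\ne0\}\subset\Omega$. Let $r$ bound the $g$-torsion of $C$. For large $M$ we have, over $C[1/g]$,
\[
 q(g^M)=e,\qquad g^M\alpha(g^M)=g^r\alpha_0,\qquad\text{with }e\in1+gC,\ \alpha_0\in C^n.
\]
The ideal $J(y_0+g^r\alpha_0/e)$ of $C[1/e]$ is contained in $(g^r)$ and is killed by a power of $g$, so it is zero. Thus $y_0+g^r\alpha_0/e$ is a point of $U$ over a neighbourhood of $\{g=0\}$. The point $c(g^M)$ is defined on an open subset of $\spec C[1/g]$ containing $\{g=1\}$. These two open sets contain all closed points of $\spec C$, so they cover it. The two points agree on the overlap and glue to the required $a\in U(C)$.

\smallskip
\emph{Step 2. For every $l\ge1$, some point of $U(B)$ is congruent to $\hat y$ modulo $\fm^l$.}

Call an ideal $\fa\subset\fm^l$ \emph{good} if there are a multisection $(P,a)$ of $U$ over $B$, a monic $Q\in B[z]$ and $t\in B$ such that
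\[
 P\equiv(z-t)Q\bmod\fa,\qquad a\equiv y_0\bmod(\fa,Q),\qquad a(t)\equiv\hat y\bmod\fm^l.
\]
It suffices to show that the zero ideal is good. If it is not, let $\fa\subset\fm^l$ be maximal among the ideals that are not good. By Step 1 it contains no power of $\fm$. So there are a prime $\fp\supset\fa$ and an element $\varepsilon\in\fm^l\setminus\fp$.

By Lemma~\ref{l:retract}(ii) there is a retracting $f$ with $f(y_0)\notin\fp$. Set $h=\varepsilon f(y_0)$, and let $r$ bound the $h$-torsion of $B/\fa$. The ideal $\fa+(h^{m+r})$ lies in $\fm^l$ and is strictly larger than $\fa$, so it is good. Apply Lemma~\ref{l:sheet} with $b=y_0$. Since $h\in\fm^l$, it shows that $\fa$ is good, a contradiction.

\smallskip
\emph{Step 3.} Suppose that $\bar y$ does not lift. Let $\fb\supset I$ be maximal among the ideals such that $\bar y\bmod\fb$ does not lift to $U(B)$. By Step 2, $\fb$ contains no power of $\fm$. Choose a prime $\fp\supset\fb$, an element $\varepsilon\in\fm\setminus\fp$, and a retracting $f$ with $f(\bar y)\ne0$ modulo $\fp$. Let $h$ be the product of $\varepsilon$ and a lift of $f(\bar y)$, and let $r$ bound the $h$-torsion of $B/\fb$. By maximality, some $a\in U(B)$ agrees with $\bar y$ modulo $\fb+(h^{m+r})$. Then Lemma~\ref{l:adjust} lifts $\bar y\bmod\fb$, a contradiction.
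\end{proof}

\section{Proof of Theorem~\ref{LiftThm}}\label{s:lift}

We begin over a field $k$, which may be finite. We use the following presentation lemma \cite[Proposition 2.3]{CF}. Let $U$ be a smooth affine $k$-scheme of pure dimension $N>0$, and let $Z\subset U$ be closed and nowhere dense. Then every finite subset of $U$ has an affine open neighbourhood $U'$ with a smooth morphism $\pi:U'\to S$ to an affine open $S\subset\A^{N-1}_k$ such that $Z\cap U'$ is finite over $S$.

\begin{lem}\label{l:field}
A smooth projective retract rational $k$-variety $Y$ has the lifting property over $k$.
\end{lem}

\begin{proof}
We may assume that $\dim Y>0$. Let $\bar y\in Y(B/I)$ with $I\subset\mathfrak r=\rad B$. Choose a chart $U$ containing $\bar y$ and a retracting $f$ that is non-zero on $U$. Apply the presentation lemma to $Z=U\cap\{f=0\}$ and to the images of the closed points of $\spec B/I$. Since $S$ is open in an affine space, $\pi(\bar y)$ lifts to $S(B)$. Let $\spec D=U'\times_S\spec B$. This is a smooth relative curve over $B$, and $\bar y$ gives a surjection $D\to B/I$. Let $\fy$ be its kernel.

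The $B$-algebras $D/(f)$ and $D/\fy$ are finite, hence so is $D/f^m\fy$. Replace $D$ by its semi-local ring at the closed points of $\spec D/f^m\fy$. Then $D/\mathfrak rD$ is a product of one-dimensional semi-local Dedekind domains. Choose $\tau\in\fy$ generating the image of $\fy$ in it. The image of $\tau$ is not a zero divisor, so $E=D/(\tau)$ is flat over $B$. Moreover $\mathfrak rE\subset\rad E$ and $E/\mathfrak rE=B/\mathfrak r$. Thus $B\to E$ is faithfully flat and induces an isomorphism of $\mathfrak r$-adic completions.

If a quotient $E/\fk$ is finite over $B$, then it equals $B/\fd$ for some ideal $\fd$, by Nakayama's lemma. Passing to completions gives $\fk=\fd E$. Applying this twice, we obtain $\fy E=IE$ and
\[
 E/f^mIE=B/\fd,\qquad\fd E=f^mIE.
\]
Let $a\in B^n$ lift the image in $B/\fd$ of the coordinate vector of $U$. Then $a$ lifts $\bar y$, and $J(a)\subset\fd$. In $E$ we have $f(a)\equiv f\bmod f^mI$, so $f(a)E=fE$. By faithful flatness $\fd=f(a)^mI$. Now Lemma~\ref{l:correct} with $\fc=I$ lifts $\bar y$.
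\end{proof}

\begin{lem}\label{l:curve}
Let $Y$ be as in Lemma~\ref{l:field}, let $B$ be a semi-local $k$-algebra, and let $y_0,y_1\in Y(B)$. There is a morphism $c:\P^1_B\to Y$ with $c(0)=y_0$ and $c(1)=y_1$ such that $H^1(c^*T_Y(-2))=0$ on each closed fibre.
\end{lem}

\begin{proof}
Choose a chart $U\subset\A^n_k$, $n\ge1$, containing both points. By Lemmas~\ref{l:field} and~\ref{l:retract}(ii), there is a retraction $\rho$ defined along both. It extends to a morphism $\rho:\P^n_k\setminus Z\to Y$, where $Z$ is closed of codimension at least $2$. Let $\tilde Z\subset\A^{n+1}_k$ be the cone over $Z$, including the origin. Set $p_i=(1,y_i)\in B^{n+1}$.

First work over the residue field $F$ of a maximal ideal of $B$. Some form of degree $e\ge1$ vanishes on $\tilde Z$ but not at $p_0$. So a line with direction $p_0$ meets $\tilde Z$ in at most $e$ points. The closure $W$ of $\tilde Z+\A^1p_0$ is a proper subset of $\A^{n+1}_F$. Let $\Sigma\subset\A^1_F$ be the finite set consisting of $0$, $1$ and the closed points whose residue field has at most $e$ elements.

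Choose $v_0\in F[u]^{n+1}$ with value $p_1$ at $1$ and value $p_0$ on the rest of $\Sigma$. Its entries may be changed by arbitrary elements of the ideal of $\Sigma$, which is an infinite set. We can therefore arrange that $v_0^{-1}(W)$ is finite. For every large $d$, the Chinese remainder theorem gives a monic $\lambda\in F[u]$ of degree $d$ that vanishes on $\Sigma$ and is such that $v=v_0+\lambda p_0$ misses $\tilde Z$ at the points of $v_0^{-1}(W)\setminus\Sigma$. Then $v$ misses $\tilde Z$ everywhere, has leading coefficient $p_0$, and satisfies $v(0)=p_0$ and $v(1)=p_1$.

Take the same $d$ for all maximal ideals. Lift these vectors to $v\in B[u]^{n+1}$ of degree $d$ with $v(0)=p_0$ and $v(1)=p_1$. Since $\P^1_B$ is proper over $B$, the vector $v$ defines a morphism $\gamma:\P^1_B\to\P^n\setminus Z$. Set $c=\rho\circ\gamma$. On a closed fibre the composite
\[
 \cO(d)^{n+1}\to\gamma^*T_{\P^n}\to c^*T_Y
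\]
is surjective at $u=0$, because $\rho$ is a retraction near $y_0$. Its cokernel is therefore torsion, and $H^1(c^*T_Y(-2))=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{LiftThm}]
We use induction on $\dim A$. Fix $y_0\in Y(A)$. Let $B$ be a semi-local $A$-algebra, let $I\subset\rad B$, and let $\bar y\in Y(B/I)$. Set $\fm=(\rad A)B\cap\rad B$. A prime $\fp\not\supset\fm$ lies over a non-maximal prime of $A$. By induction, $Y$ has the lifting property over $B_\fp$.

The ring $B/\fm$ is a finite product of semi-local algebras over residue fields of $A$. By Lemma~\ref{l:field}, the point $\bar y\bmod(I+\fm)$ lifts to $y_1\in Y(B/\fm)$. The points $\bar y$ and $y_1$ glue over $B/(I\cap\fm)$. The result lifts to a point $\hat y$ over the henselization $B^h$ of $B$ along $\fm$.

Consider the $B^h$-scheme of morphisms $\P^1\to Y$ sending $0$ to $y_0$ and $1$ to $\hat y$. It is a disjoint union of quasi-projective schemes, and it is smooth over $B^h$ wherever $H^1(c^*T_Y(-2))=0$; see \cite[II.1.7]{Ko}. Lemma~\ref{l:curve} gives a point of its smooth locus over $B/\fm$. This point lifts to $B^h$. Hence $\hat y$ is linked to $y_0$, and Proposition~\ref{p:approx} lifts $\bar y$.
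\end{proof}

\section{Proof of Theorem~\ref{CritThm}}\label{s:crit}

Let $A$ be semi-local, and let $Y$ be a smooth projective $A$-scheme with retract rational fibres. We first record a gluing rule.
\begin{quote}
(G) If $C$ is a semi-local $A$-algebra, $I_1I_2=0$, and $Y$ has points over $C/I_1$ and over $C/I_2$, then $Y(C)\ne\emptyset$.
\end{quote}
Indeed, by Theorem~\ref{LiftThm} over $C/I_2$, the two points can be chosen to agree modulo $I_1+I_2$. They then glue modulo $I_1\cap I_2$, which is a nilpotent ideal.

Let $\mathcal C$ be a finite free algebra over $A[s_1,\dots,s_w]$. For an $A$-algebra $B$ and $s\in B^w$, let $\mathcal C_s$ be the resulting $B$-algebra. The functor
\[
 Y'(B)=\{(s,a):s\in B^w,\ a\in Y(\mathcal C_s)\}
\]
is a Weil restriction over $\A^w_A$. It is represented by a smooth quasi-projective $A$-scheme \cite[A.5]{CGP}.

\begin{lem}\label{l:weil}
Assume that $Y(A_\fp)\ne\emptyset$ for all non-maximal primes $\fp$, and that $Y'(A)\ne\emptyset$. Then $Y'(A)\to Y'(A/I)$ is surjective for every $I\subset\rad A$.
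\end{lem}

\begin{proof}
Let $A^h$ be the henselization along $\rad A$. The closed fibres of $Y$ have rational points, so $Y(A^h)\ne\emptyset$. By Theorem~\ref{LiftThm}, $Y$ has the lifting property over $A^h$ and over $A_\fp$ for each non-maximal $\fp$. The same holds for $Y'$: lift first $s$ and then $a$.

Thus a point of $Y'(A/I)$ lifts to $A^h$. Moreover, any two points of $Y'(A^h)$ are linked. To see this, apply the lifting property to the ideal $(u(u-1))$ in the semi-local ring of $\A^1_{A^h}$ at the closed points of the sections $0$ and $1$. Now apply Proposition~\ref{p:approx} with $\fm=\rad A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{CritThm}]
A scheme with a section clearly has index one. For the converse, note that index one passes to quotients and localizations. By induction on the dimension, we may assume that $Y(A_\fp)\ne\emptyset$ for non-maximal $\fp$. By Noetherian induction, we may also assume that $Y(A/I)\ne\emptyset$ for every $I\ne0$. In view of (G), only the case of a domain $A$ remains. We may assume that $A$ is not a field. Let $K$ be its fraction field.

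\smallskip
\emph{Step 1. Let $\spec D\subset Y$ be integral, and finite surjective of generic degree $d$ over $A$. Then $Y$ has a multisection of degree $d$ over $A$.}

Choose generators $\theta_1,\dots,\theta_l\in D$ of the fraction field of $D$ over $K$, where $\theta_i$ has degree $d_i\ge2$ over $K(\theta_1,\dots,\theta_{i-1})$. Multiply them successively by non-zero elements of $A$ so that the minimal polynomial $P_i$ of $\theta_i$ has coefficients in $A[\theta_1,\dots,\theta_{i-1}]$. Then
\[
 D_0=A[\theta_1,\dots,\theta_l]=A[z_1,\dots,z_l]/(P_1,\dots,P_l)
\]
is free of rank $d$. There is a non-zero $h\in\rad A$ with $hD\subset D_0$.

Choose a point of $Y(A/h)$ and a chart containing it. By Theorem~\ref{LiftThm} over $D$, its image in $Y(D/hD)$ lifts to $Y(D)$. The coordinates of the lift lie in $A+hD\subset D_0$. Thus $Y(D_0)\ne\emptyset$. If $d=1$, we are done.

Otherwise write $P_i$ as $z_i^{d_i}$ plus a linear combination of the monomials $z_1^{e_1}\cdots z_i^{e_i}$ with $e_j<d_j$. Let all the coefficients vary. This gives a finite free algebra $\mathcal C$ as above, with $Y'(A)\ne\emptyset$. Over $A/\rad A$ consider the member
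\[
 P_1=z_1^{d_1},\qquad P_i=z_i^{d_i}-z_{i-1}\quad(i>1).
\]
The scheme $Y$ has a point over this algebra, since it has one over $A/\rad A$. By Lemma~\ref{l:weil} this pair lifts to $A$. By Nakayama's lemma the lifted algebra has basis $1,z_l,\dots,z_l^{d-1}$. So it gives a multisection of degree $d$.

\smallskip
\emph{Step 2.} By (G), applied to $A[z]/(PQ)$, the degrees of multisections form an additive semigroup. By Step 1 their greatest common divisor is $1$. So there is a multisection $(Q,b)$ of some degree $d$, and there is one of degree $d+1$.

Choose a chart $U$ containing $b$ and a rational point of each closed fibre. By Lemmas~\ref{l:field} and~\ref{l:retract}(ii), there is a retracting $f$ such that $f(b)$ is invertible in $K[z]/(Q)$. Then $f(b)$ divides, in $A[z]/(Q)$, some non-zero $h\in\rad A$.

By Theorem~\ref{LiftThm}, $Y$ has the lifting property over $A/h^{m+1}$. Hence $U$ has a point, and the lifting property, over this ring. So $b\bmod h^{m+1}$ extends to a point $\bar a$ of $U$ over $(A/h^{m+1})[z]/(zQ)$. Apply Lemma~\ref{l:weil} to the family of all monic polynomials of degree $d+1$. It lifts $(zQ,\bar a)$ to a multisection $(P,a)$ over $A$, which lies in $U$.

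Finally apply Lemma~\ref{l:sheet} with $\fa=0$, $r=1$ and $t=0$. We obtain a multisection $((z-t')Q,a')$ over $A$, and $a'(t')\in Y(A)$.
\end{proof}

\section{Proof of Theorem~\ref{IndexThm}}\label{s:index}

Let $A$ be a regular semi-local domain with fraction field $F$. Let $Y$ be a smooth projective $A$-scheme of pure relative dimension $N\ge1$ with an $F$-point. The \emph{degree} of a cycle of codimension $N$ on $Y$ is the degree of its restriction to $Y_F$. Let $\iota(A)$ be the greatest common divisor of the degrees of the integral closed subschemes of $Y$ that are finite and surjective over $A$.

\begin{lem}\label{l:tor}
If $\iota(A)=1$, then $Y_B$ has index one for every $A$-algebra $B$.
\end{lem}

\begin{proof}
Let $\spec D\subset Y$ be finite of degree $d$, and let $\fp$ be a prime of $B$. Since $A$ is regular, $D$ has a finite free resolution. Hence
\[
 d=\textstyle\sum_i(-1)^i\dim_{k(\fp)}\mathrm{Tor}^A_i(D,k(\fp)).
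\]
Each $\mathrm{Tor}$ is a module of finite length over $D\otimes_Ak(\fp)$. So $d$ is an integral combination of the degrees of the points of $\spec(D\otimes_Ak(\fp))$. The closures of these points in $Y_B$ are finite and surjective over $B/\fp$.
\end{proof}

\begin{lem}\label{l:chern}
If the residue fields of $A$ are infinite, then $\iota(A)$ divides $(N-1)!$. It also divides $\deg c_1(L)^N$ for every line bundle $L$ on $Y$.
\end{lem}

\begin{proof}
Let $q:Y^+\to Y$ be a tower of projective bundles, of relative dimension $M$ over $A$. General sections of $M$ very ample line bundles cut out a subscheme of $Y^+$ that is finite over $A$. Its degree is divisible by $\iota(A)$. So $\iota(A)$ divides the degree of every product of $M$ first Chern classes of line bundles on $Y^+$. Taking $Y^+=Y$ gives the second claim.

Let $Z\subset Y$ be the closure of the $F$-point. Since $Y$ is regular, $\cO_Z$ has a finite resolution by vector bundles. We have $\deg c_N(\cO_Z)=\pm(N-1)!$ by \cite[Example 15.3.1]{Fu}. Choose $Y^+$ so that all these bundles acquire full flags. There is a product $\xi$ of first Chern classes with $q_*\xi=1$. Apply the first paragraph to $\xi\cdot q^*c_N(\cO_Z)$.
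\end{proof}

\begin{proof}[Proof of Theorem~\ref{IndexThm}]
Case (c) follows from the two lemmas with $A=R(t)$.

\smallskip
\emph{Case {\rm(a)}.} We may assume that $R$ is flat and geometrically regular over a semi-local Dedekind domain $\Lambda$, possibly a field. Replacing $\Lambda$ and $R$ by $\Lambda(t)$ and $R(t)$, we make the residue fields of $\Lambda$ infinite. By Popescu's theorem \cite[Tag 07GC]{SP}, $R$ is a filtered colimit of smooth $\Lambda$-algebras. So $Y$ and its rational section descend to a smooth integral affine $\Lambda$-scheme $X$, say of relative dimension $d$. By Lemma~\ref{l:tor}, it suffices to prove $\iota(A)=1$ when $A$ is the semi-local ring of $X$ at a finite set $\mathbf x$ of points that are closed in their $\Lambda$-fibres.

Now $Y$ is smooth over $\Lambda$ of relative dimension $n=d+N$. Let $\bar Y$ be its closure in a projective space over $\Lambda$, and set $e=\deg c_1(\cO(1))^N$. By Lemma~\ref{l:chern}, $\iota(A)$ divides $e$. Let $Z$ be an effective cycle of codimension $N$ on $Y$ with $\Lambda$-flat components, and let $\bar Z$ be its closure. Set $\delta(Z)=\max_{x\in\mathbf x}\dim Z_x$, and suppose that $\delta(Z)>0$.

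Choose $n+1$ linear forms defining a finite morphism $\pi:\bar Y\to\P^n_\Lambda$ such that, for each $x\in\mathbf x$,\\
(i) $\pi$ is \'etale at the generic points of $Z_x$;\\
(ii) only finitely many pairs of geometric points $y\ne z$, with $y\in Y_x$ and $z\in\bar Z$, satisfy $\pi(y)=\pi(z)$.\\
Over each point of $\spec\Lambda$ these conditions hold for general forms. For (ii), the pairs depend on at most $N+d=n$ parameters, and each pair imposes $n$ conditions on the forms. Since $\spec\Lambda$ is finite and its residue fields are infinite, such forms exist over $\Lambda$.

The morphism $\pi|_Y$ is flat. So
\[
 Z'=(\pi|_Y)^*\pi_*\bar Z-Z
\]
is again effective of codimension $N$, with $\Lambda$-flat components. Let $y\in Y_x$ be a geometric point that occurs in none of the pairs in (ii). If $y\notin Z$, then $y\notin Z'$. If $y\in Z$ and $\pi$ is \'etale at $y$, then again $y\notin Z'$. Indeed, over the strict henselization at $\pi(y)$, the cycle $\bar Z$ lies on the component of $\bar Y$ through $y$, and that component maps isomorphically to the base. By (i) we get $\delta(Z')<\delta(Z)$.

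Over the fraction field of $\Lambda$, the cycle $\pi_*\bar Z$ is rationally equivalent to a multiple of a linear subspace. Hence $\deg Z'\equiv-\deg Z\bmod e$. Start from the closure of the rational section and iterate. We reach a cycle that is finite over $A$ and has degree $\pm1$ modulo $e$. Thus $\iota(A)=1$.

\smallskip
\emph{Case {\rm(b)}.} By \cite{Po}, $R$ is a filtered colimit of regular local rings essentially of finite type over $\mathbb Z$. So $Y$, its embedding and its rational section descend to such a ring $A$, with $A\to R$ local. By Lemma~\ref{l:chern}, $\iota(A(t))$ is prime to $p$. Adding variables replaces $\iota$ by a divisor. By Lemma~\ref{l:tor}, it remains to show that each prime $\ell\ne p$ is prime to $\iota(A(T))$ for some $T$.

By Gabber's theorem \cite[Theorem 2.4]{IT}, an integral separated flat scheme of finite type over $\mathbb Z_{(p)}$ has a projective alteration of degree prime to $\ell$ with regular source. Apply this to a model of the closure of the rational section. We obtain a regular closed subscheme $Z\subset M=Y\times\P^w$ of pure codimension $c=N+w$, whose generic fibre has degree prime to $\ell$.

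Let $\tilde M$ be the blow-up of $M$ along $Z$, with exceptional divisor $E$. Let $L$ be ample on $M$, and choose $j$ such that $H=\ell jL-E$ is very ample on $\tilde M$. Let $Z'\subset\tilde M_{A(T)}$ be the intersection of $c$ hyperplanes whose coefficients are independent variables $T$. It is a localization of a vector bundle over $\tilde M$, so it is regular. If $x$ is the closed point of $\spec A$, then
\[
 \dim\tilde M_x\le\max(c,\ \dim Z_x+c-1).
\]
So the closed fibre of $Z'$ has dimension at most $\max(0,\dim Z_x-1)$. The generic degree of $Z'$ is
\[
 H^c\equiv(-E)^c=-\deg Z\pmod\ell.
\]
Embed $\tilde M$ in some $Y\times\P^{w'}$ over $Y$, and repeat with $Z'$ in place of $Z$. We reach a finite $A(T)$-scheme that maps to $Y$ and has degree prime to $\ell$, as required.
\end{proof}

\section{Proof of Theorems~\ref{MainThm} and~\ref{SectionThm}}\label{s:final}

\begin{proof}[Proof of Theorem~\ref{SectionThm}]
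Since $R$ is regular and $Y$ is proper, the $K$-point gives a rational point on every fibre. By $(*)$, all fibres are retract rational. If $N=0$, then $Y=\spec R$. Otherwise Theorems~\ref{IndexThm} and~\ref{CritThm} give $Y(R(T))\ne\emptyset$.

We remove the variables one at a time. Suppose that $Y$ has a point over $R[t,1/g]$, where $g$ is non-zero modulo every maximal ideal of $R$. For each large $d$, choose a monic $P$ of degree $d$ such that $P\equiv1\bmod g$ over the residue field of every maximal ideal. Then $g$ is invertible in $R[t]/(P)$. So $Y$ has multisections of all large degrees, and therefore has index one. By Theorem~\ref{CritThm} we have $Y(R)\ne\emptyset$. Theorem~\ref{LiftThm} now gives the lifting property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Let $y\in Y(K)$ be the image of a $K$-point of $\cG$. By Theorem~\ref{SectionThm} there is a point $s\in Y(R)$. By Lemma~\ref{l:curve} there is a morphism $c:\P^1_K\to Y_K$ with $c(0)=y$ and $c(1)=s_K$.

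The fibres of a principal $\bG$-bundle on $\P^1_K$ at any two rational points are isomorphic \cite[Theorem 3.5]{CF}. The bundle $c^*\cG$ is trivial at $0$. Hence the principal $\bG$-bundle $s^*\cG$ over $R$ is trivial over $K$. By \cite{FP,Pa} if $R$ contains a field, and by \cite{Liu} in general, $s^*\cG$ is trivial. A section of it is an $R$-point of $\cG$.
\end{proof}

\end{document}
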